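# Strong solutions for the dynamical Edwards model in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a string in $\mathbb R^3$ which is driven by space–time white noise and repels itself through a Dirac potential. This is the Langevin dynamics of the three-dimensional Edwards polymer measure. For every coupling constant and almost every initial chain, we construct a global strong solution and prove pathwise uniqueness. The mollified equations converge to this solution in probability, without counterterms. The proof combines stochastic sewing along regularised flows with Bismut's formula.

## 1 Introduction

We study the equation
$$
(\partial_t-\tfrac12\partial_x^2)u(t,x)=-\frac\lambda2\int_0^1\nabla\delta_0\big(u(t,x)-u(t,y)\big)\,dy+\xi(t,x),\qquad x\in[0,1],\tag{1.1}
$$
with Neumann boundary conditions. Here $u$ takes values in $\mathbb R^3$, $\xi$ is a space–time white noise and $\lambda\ge0$. We prove that (1.1) has a unique global strong solution for almost every initial condition with respect to the Edwards measure.

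Equation (1.1) is the Rouse model of a polymer with excluded volume [DE]. Its formal invariant law is the Wiener measure weighted by $\exp(-\lambda\iint_{x<y}\delta_0(z(x)-z(y)))$. In two dimensions this measure was constructed by Varadhan and is absolutely continuous with respect to the Wiener measure. In three dimensions it was constructed by Westwater [W] and, by a simpler method, by Bolthausen [Bol]. It is then singular for every $\lambda>0$.

Markov processes which preserve the Edwards measure have been obtained from Dirichlet forms, by Albeverio, Hu, Röckner and Zhou [AHRZ] in the plane and by Albeverio, Kusuoka, Liang and Nakashima [AKLN] in three dimensions. The form in [AKLN] uses the Cameron–Martin gradient, whereas (1.1) corresponds to the $L_2$ gradient. The authors of [AKLN] point out that an approach to these measures through stochastic PDEs is missing, and that it is unknown whether their process solves a stochastic equation. To our knowledge, no strong solution of (1.1) has been constructed before.

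For heat equations with a local drift $b(u)$, strong well-posedness for $b$ of Besov regularity above $-1$ is due to Athreya, Butkovsky, Lê and Mytnik [ABLM], and to Dareiotis, Holland and Lê [DHL] for multiplicative noise. Butkovsky and Mytnik [BM] prove weak uniqueness above $-3/2$. Nonlocal drifts which are Hölder continuous on $L_2$ are treated in [ABGS]. None of these results covers (1.1). Its drift is both nonlocal and distributional, and by power counting it is as large as a local drift of regularity $-2$.

We use several known ideas. Our martingale decomposition is a form of Lê's stochastic sewing [L]. From [DHL] we take the device of restarting a nonlinear flow from the solution and measuring the defect in a Hölder norm of order about $1/2$. We also use Bismut's integration by parts [Bi], local nondeterminism, and Bourgain's invariant measure argument [Bou]. The existence of the Edwards measure is an input: we construct the dynamics, not the measure.

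Section 2 fixes notation and Section 3 states the result. Section 4 collects preliminaries. Section 5 shows that regular configurations remain regular, and Section 6 estimates the drift. Section 7 studies the regularised flows, and Section 8 compares two solutions. The main theorem is proved in Section 9. The appendix contains the bounds on the polymer measures.

## 2 Notation

Let $\mathscr X=C([0,1];\mathbb R^3)$, with the supremum norm $\|\cdot\|$. We abbreviate $z_{xy}=z(x)-z(y)$. Derivatives of a map $B$ on $\mathscr X$ are denoted by $B',B''$ or $B^{(j)}$ and are measured in the operator norm. A scale $r\le1$ is *dyadic* if it is a power of $2$.

Let $P_t$ be the Neumann semigroup of $\frac12\partial_x^2$, with kernel $p_t$. The noise $\xi$ is white with respect to a filtration $(\mathscr F_t)$, and $\mathbb E^s=\mathbb E(\cdot|\mathscr F_{s\vee0})$. For an $\mathscr X$-valued process $u$ we put
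$$
\Psi_{s,t}=\int_s^tP_{t-q}\,\xi(dq),\qquad X^s_t=P_{t-s}u_s+\Psi_{s,t},\qquad D_{s,t}=u_t-X^s_t .
$$
Then $D_{s,t}=P_{t-q}D_{s,q}+D_{q,t}$ for $s\le q\le t$.

A quantity is *negligible* in a small parameter $r$ if it is $O(r^p)$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Intersections of polynomially many such events again hold w.o.p. Our constants do not depend on the probability space. Each estimate can therefore be restarted at a time $s$, conditionally on any event in $\mathscr F_s$.

We choose small parameters in the order $10^{-3}\ge\beta\gg a\gg\kappa>0$ and set
$$
\theta=a/2,\qquad\omega(\tau)=\tau^{-1/2+2\beta}\quad(0<\tau\le1).
$$
Constants in $\lesssim$ may depend on these parameters, on $\lambda$, on the mollifier and on the order of a moment. At a scale $r$, we write $A\lessapprox B$ if $A\lesssim r^{-Ca}B$ with an absolute constant $C$.

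## 3 Formulation and main result

### 3.1 The equation and the theorem

A *mollifier* is an even Schwartz function $\rho$ on $\mathbb R^3$ with integral one, and $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$. For an even kernel $V$ and a gap $\eta\ge0$, define
$$
b[V,\eta](z)(x)=-\frac\lambda2\int_0^1\mathbf 1_{|x-y|\ge\eta}\,\nabla V(z_{xy})\,dy .
$$
Let $u^{\varepsilon,\eta}$ be the mild solution of
$$
(\partial_t-\tfrac12\partial_x^2)u=b[\rho_\varepsilon,\eta](u)+\xi.\tag{3.1}
$$
This is a gradient system with a smooth bounded potential. The shape $u_t-u_t(0)$ is reversible with respect to the probability measure $\nu^{\varepsilon,\eta}$ whose density with respect to the Wiener measure is proportional to $\exp(-\lambda\iint_{y\ge x+\eta}\rho_\varepsilon(z_{xy}))$.

We use the following known facts, due to Bolthausen for small $\lambda$ and to Albeverio and Zhou in general; see [AKLN, Section 1.1]. For Gaussian $\rho$ and fixed $\eta>0$, the double integral above converges almost surely as $\varepsilon\to0$, so $\nu^{\varepsilon,\eta}$ converges in total variation. As $\eta\to0$, these limits converge weakly to a probability measure $\nu_\lambda$, the *Edwards measure*.

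Fix a mollifier $\vartheta$ with $\hat\vartheta(k)=1$ for $|k|\le1$ and $\hat\vartheta(k)=0$ for $|k|\ge2$. For dyadic $r$ let
$$
D^r_{s,t}=\int_s^tP_{t-q}\,b[\vartheta_r,0](u_q)\,dq .
$$
The next definition is in the spirit of [ABLM].

**Definition 3.1** (Regularised solution). A continuous adapted process $u$ is a *regularised solution* of (1.1) if, almost surely, $D^r_{0,t}\to D_{0,t}$ locally uniformly in $t$ as $r\to0$.

**Definition 3.2** (The class $\mathscr U$). A regularised solution belongs to $\mathscr U^\delta$ if on every bounded time interval there is an almost surely finite $C$ such that, for all $s\le t$ and dyadic $r$,
$$
\|D_{s,t}\|\le C|t-s|^{9/20},\qquad\|D_{s,t}-D^r_{s,t}\|\le C\big(|t-s|^{1/2+\delta}+r^{9/5}\big).\tag{3.2}
$$
We set $\mathscr U=\bigcup_{\delta>0}\mathscr U^\delta$.

**Theorem 3.3** (Well-posedness). *Let $\lambda\ge0$. There is a Borel set $\mathscr Z\subset\mathscr X$, invariant under translations of $\mathbb R^3$ and with $\nu_\lambda(\mathscr Z)=1$, such that the following hold.*

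*(a) For every $z\in\mathscr Z$ there is a global regularised solution $u\in\mathscr U$ with $u_0=z$, adapted to the filtration generated by $\xi$. Every solution in $\mathscr U$ with the same noise and initial condition coincides with $u$ almost surely.*

*(b) There is an absolute constant $c>0$ such that, for every $z\in\mathscr Z$, every mollifier and every $T$, the solutions of (3.1) started from $z$ satisfy*
$$
\mathbb P\Big(\sup_{t\le T}\|u^{\varepsilon,\eta}_t-u_t\|>(\varepsilon\vee\eta)^c\Big)\to0\qquad\text{as }\varepsilon\vee\eta\to0 .
$$

*(c) If $u_0$ has law $\nu_\lambda$ and is independent of $\xi$, then $u_t-u_t(0)$ is stationary and reversible.*

**Remark 3.4.** The choice $\eta=0$ is allowed in (b). As in [ABLM, DHL], uniqueness is asserted in a class defined by the regularity of the drift term. We make no claim for initial conditions outside $\mathscr Z$.

### 3.2 Overview of the proof

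We decompose the Dirac mass into pieces at dyadic scales $r$. The force $B_r$ due to one piece has size $r^{-2}$, and still $r^{-1}$ after averaging along the string. Its conditional expectation, given the state about $r^4$ units of time earlier, is much smaller. The driftless evolution contributes almost nothing to it. The first correction is formally of order one, but it cancels by a parity argument. What remains is of order $r^\theta$.

Strong solutions require a bound on the linearised equation, which involves $B_r'$. Further expansion would produce divergent terms whose cancellations must be tracked. Instead we apply Bismut's formula to the interacting flow. It turns the small conditional expectation of $B_r$ directly into a bound for $B_r'$.

This proves stability of the flow with cutoff $\varepsilon$ for a time $\varepsilon^\gamma$. To reach times of order one, we show that the linearisations at two cutoffs are close and pass successively to coarser cutoffs. These estimates hold while the string does not have too many near-contacts. The invariant measure ensures this for all time.

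## 4 Preliminaries

### 4.1 Gaussian and martingale estimates

**Lemma 4.1.** *Let $\Psi_t$ be one coordinate of $\Psi_{0,t}$, where $t\le1$.*

*(a) Let $\alpha^4\le t$. Condition on all $\Psi_q(y')$, $q\le t$, with $q\le t-\alpha^4$ or $|y'-y|\ge\alpha^2$. Then the conditional variance of $\Psi_t(y)$ is $\gtrsim\alpha^2$.*

*(b) For $q\le t$ we have $|\mathrm{Cov}(\Psi_t(y),\Psi_t(x)-\Psi_q(x'))|\lesssim|x-x'|+(t-q)^{1/2}$.*

*(c) W.o.p. in $r_0$, for all $s\le t\le r_0$ and $|x-y|\le r_0$,*
$$
\|\Psi_{s,t}\|\le|t-s|^{(1-\kappa)/4},\qquad|(\Psi_{s,t})_{xy}|\le|x-y|^{(1-\kappa)/2}.
$$

*Proof.* For (a), take a bump function $\phi$ which satisfies the Neumann condition, vanishes at the conditioning points and has $\phi(t,y)=1$. We can arrange that $f=(\partial_q-\frac12\partial_x^2)\phi$ has $L_2$ norm $\lesssim\alpha^{-1}$. Since $\mathrm{Cov}(\Psi_q(y'),\xi(f))=\phi(q,y')$, every linear combination $L$ of the conditioning variables satisfies $1\lesssim\alpha^{-1}\|\Psi_t(y)-L\|_{L_2}$.

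Part (b) follows from $\mathrm{Cov}(\Psi_t(y),\Psi_q(x))=\frac12\int_{t-q}^{t+q}p_s(x,y)\,ds$ and $\int_0^2|\partial_xp_s|\,ds\lesssim1$. Part (c) follows from Kolmogorov's criterion. ∎

**Lemma 4.2.** *If $Z$ is adapted and $\mathbb E^{q-\ell}Z_q=0$ for all $q$, then for $p\ge2$,*
$$
\Big\|\int_s^tZ_q\,dq\Big\|_{L_p}^2\lesssim\ell\int_s^t\|Z_q\|_{L_p}^2\,dq .
$$

*Proof.* Split the integral into blocks of length $\ell$. The even blocks and the odd blocks each form a martingale difference sequence. Apply the Burkholder–Davis–Gundy and Minkowski inequalities. ∎

### 4.2 Regular configurations

With $I$ ranging over the subintervals of $[0,1]$, define
$$
O_r(z)=r^{-1}\sup_{|x-y|\le r^2}|z_{xy}|,\qquad
\mathcal C_r(z)=\sup_I\frac{|\{(x,y)\in I\times I^c:|z_{xy}|<r\}|}{r^3|I|^{1/2}} .
$$
Let $\mathcal G(\kappa,r_0)$ be the set of $z$ with $O_r(z)\vee\mathcal C_r(z)\le r^{-\kappa}$ for all $r\le r_0$. It is closed and translation invariant. Up to additive and multiplicative constants, it suffices in $\mathcal C_r$ to consider intervals of length at least $r^6$ with endpoints on a grid of mesh $r^8$. Clearly
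$$
\mathcal C_r(z')\le(\mu/r)^3\,\mathcal C_\mu(z)\qquad\text{if }r+2\|z-z'\|\le\mu.\tag{4.1}
$$
For $t=h^4\le1$, the usual heat kernel estimates give
$$
\begin{gathered}
h^{-1}\|P_tz-z\|+h\|\partial_xP_tz\|+h^3\|\partial_tP_tz\|\lesssim O_h(z),\\
O_r(P_tz)\lesssim O_r(z)\wedge h^{-1}\|z\|.
\end{gathered}\tag{4.2}
$$

**Lemma 4.3.** *Let $z$ lie within distance $\mu\le r_0/6$ of $\mathcal G(\kappa,r_0)$, and let $\psi=p_\tau(x_0,\cdot)$. Then*
$$
\iint|\psi_{xy}|\,\mathbf 1_{|z_{xy}|<\mu}\,dx\,dy\lesssim\mu^{3-\kappa}\tau^{-1/4},\qquad
\sup_x\int\mathbf 1_{|z_{xy}|<\mu}\,dy\lesssim\mu^{2-3\kappa}.
$$

*Proof.* Replacing $\mu$ by $3\mu$, we may assume that $z\in\mathcal G(\kappa,r_0)$. By the method of images, $\psi$ is a sum of Gaussian functions. The superlevel sets $I_s$ of each of them are intervals. The layer-cake formula bounds its contribution by $2\mu^{3-\kappa}\int_0^\infty|I_s|^{1/2}ds$, and these integrals sum to $O(\tau^{-1/4})$.

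For the second bound, take $I\ni x$ of length $\mu^{2/(1-\kappa)}$. On $I$ the oscillation of $z$ is at most $\mu$. Hence $|I|\cdot|\{y\notin I:|z_{xy}|<\mu\}|\le(2\mu)^{3-\kappa}|I|^{1/2}$. ∎

## 5 Propagation of regularity

**Lemma 5.1.** *Let $X=P_{h^4}z+\Psi_{0,h^4}$, where $z\in\mathscr X$ and $h\le1$. For an interval $I$ and a measurable set $A\subset I\times I^c$,*
$$
\big\|\,|\{(x,y)\in A:|X_{xy}|<r\}|\,\big\|_{L_p}\lesssim r^3\big(|I|^{1/2}+h^{-3}|A|\big).
$$

*Proof.* Write the $p$-th moment as an integral over $p$ pairs, and integrate the pairs one at a time. Let $d(\cdot)$ be the distance to the set formed by the remaining points and the endpoints of $I$. Then $|x-y|\ge d(x)\vee d(y)$.

By Lemma 4.1(a), the variance of $X_{xy}$ given the values at the remaining points is $\gtrsim(d(x)\vee d(y))\wedge h^2$. The conditional probability that $|X_{xy}|<r$ is therefore $\lesssim r^3(h^{-3}+(d(x)+d(y))^{-3/2})$. Finally,
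$$
\int_I\int_0^1(d(x)+d(y))^{-3/2}\,dy\,dx\lesssim\int_Id(x)^{-1/2}\,dx\lesssim|I|^{1/2}.\qquad∎
$$

**Lemma 5.2.** *Let $u$ be continuous and adapted. W.o.p. in $r_0$, we have $u_t\in\mathcal G(30\kappa,r_0^2)$ for every $t\le r_0^{200}$ with the following two properties:*

- *$\|D_{s,s'}\|\le|s'-s|^{7/16}$ for all $s\le s'\le t$;*
- *$\|u_0-z\|\le t^{1/4}$ for some $z\in\mathcal G(\kappa,r_0)$.*

*Proof.* Work on the event of Lemma 4.1(c). Put $H=t^{1/4}$ and let $q\in[t/2,t]$.

*Oscillation.* We have $D_{0,q}=\sum_{j\ge1}P_{2^{-j}q}D_{q-2^{1-j}q,\,q-2^{-j}q}$. By (4.2), $O_r(D_{0,q})\lesssim1$ and $O_r(P_q(u_0-z))\lesssim1$. Hence $O_r(u_q)\lesssim r^{-\kappa}$ for $r\le r_0$. It follows that
$$
\|u_q-z\|\lesssim H^{1-\kappa},\qquad\|u_{s'}-u_s\|\lesssim|s'-s|^{(1-\kappa)/4}\quad(t/2\le s\le s'\le t).\tag{5.1}
$$

*Contacts.* If $H\le r\le r_0^2$, then (4.1) and (5.1) give $\mathcal C_r(u_q)\le r^{-7\kappa}$.

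For smaller scales we apply Lemma 5.1 conditionally on $\mathscr F_s$ and take a union bound. W.o.p., for all dyadic $r\le r_0$, all $s<s'$ in $r^{20}\mathbb Z\cap[0,1]$ and all grid intervals $I$, writing $h=(s'-s)^{1/4}$,
$$
\begin{aligned}
&\big|\{(x,y)\in I\times I^c:\ |(X^s_{s'})_{xy}|<2r,\ |(u_s)_{xy}|<h^{1-2\kappa}\}\big|\\
&\qquad\le r^{3-\kappa}|I|^{1/2}\big(1+h^{-6\kappa}\mathcal C_{h^{1-2\kappa}}(u_s)\big).
\end{aligned}
$$
Let $r\le2H$ be dyadic and let $s'$ be the last grid time before $q$. Take $s=0$ if $r^{2/3}>H/10$. Otherwise choose $s$ with $r^{2/3}/2\le h\le r^{2/3}$. In both cases $r\lesssim h\lesssim r^{2/3}$.

By (5.1) and $h^{7/4}\ll r$, we have $\|u_q-X^s_{s'}\|\le r/2$ and $\|u_q-u_s\|\lesssim h^{1-\kappa}$, provided that $s=0$ or $s\ge t/2$. Thus
$$
\mathcal C_r(u_q)\lesssim r^{-7\kappa}\big(1+\mathcal C_{h^{1-2\kappa}}(u_s)\big).
$$
If $s=0$, the last bracket is $\lesssim r^{-\kappa}$ by (4.1). Otherwise we repeat the step at time $s$ and at the scale $h^{1-2\kappa}\in[r^{2/3},r^{3/5}]$.

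Start from $q=t$. The steps with $s>0$ use less than $t/10$ units of time in total. After absorbing constants, the accumulated exponent is at most $9\kappa\sum_j(2/3)^j<30\kappa$. ∎

## 6 Regularisation estimates

### 6.1 Decomposition of the drift

A *model* is either a pair $(V,\eta)=(\rho_\varepsilon,\eta)$, of *size* $\varepsilon\vee\eta$, or the Dirac model $(\delta_0,0)$, of size zero. A *solution* is a mild solution of (3.1) in the first case. In the second case it is an element of $\mathscr U^\delta$ for some $\delta>\beta$.

Put $V_1=V*\vartheta_1$, and $V_r=V*(\vartheta_r-\vartheta_{2r})$ for dyadic $r<1$. The functions $r^3V_r(r\,\cdot)$ are even and form a bounded set in Schwartz space. For $r<1$, the Fourier transform of $V_r$ is supported in $\{1/(2r)\le|k|\le2/r\}$. Let
$$
B_r=b[V_r,\eta],\qquad B_{\ge r}=\sum_{r'\ge r}B_{r'} .
$$
From now on, $D^r$ is defined with the drift $B_{\ge r}$ of the model at hand. Every solution then satisfies Definition 3.1 and (3.2). We have the trivial bounds
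$$
\|B_r^{(j)}\|\lesssim r^{-4-j},\qquad\|B_r-B_r^{\rm Dirac}\|\lesssim(\text{size})\,r^{-5}.\tag{6.1}
$$
Gaussian smoothing at variance $\sigma^2$ multiplies the bound on $\|\nabla^jV_r\|_\infty$ by $e^{-c\sigma^2/r^2}$.

Fix $\mathcal G=\mathcal G(\kappa,r_0)$ and call $r$ *fine* if $r\le r_0^5$. Let $m=r^{1-a}$. We split $B_r$ into two *pieces*, and assign a time lag $\ell$ to each:

- the *near* piece, in which $|x-y|\le m^2$, has $\ell=r^{19/5}$;
- the *far* piece, in which $|x-y|>m^2$, has $\ell=m^4$.

Let $B$ be a piece and $\psi=p_\tau(x_0,\cdot)$. Since $\nabla V_r$ is odd,
$$
P_\tau B(z)(x_0)=-\frac\lambda4\iint\chi(x,y)\,\psi_{xy}\,\nabla V_r(z_{xy})\,dx\,dy,\tag{6.2}
$$
where $\chi$ is a symmetric indicator function.

**Lemma 6.1.** *Let $r$ be fine and $j\le2$. The near piece satisfies $\|P_\tau B^{(j)}(z)\|\lessapprox r^{-j-8\beta}\omega(\tau)$ for all $z$. If $z$ is within distance $r^{1-2a}$ of $\mathcal G$ and $r^2\le r_1\le r$, then the far piece and $B_{\ge r_1}$ satisfy*
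$$
\|P_\tau B^{(j)}(z)\|\lessapprox r^{-1-j}\tau^{-1/4},\qquad\|P_\tau B_{\ge r_1}^{(j)}(z)\|\lessapprox r^3r_1^{-4-j}\tau^{-1/4}.
$$

*Proof.* For the near piece, use (6.2) and
$$
\int|\psi(x)-\psi(x+d)|\,dx\lesssim1\wedge d\tau^{-1/2}\le d^{1-4\beta}\omega(\tau).\tag{6.3}
$$
For a scale $r'\in[r_1,r^{1/4}]$, take $\mu=(r'\vee r)^{1-2a}$. The derivatives of $V_{r'}$ are negligible outside the ball of radius $\mu$. Hence (6.2) and Lemma 4.3 give a bound $\lessapprox(r')^{-4-j}(r'\vee r)^3\tau^{-1/4}$. For $r'>r^{1/4}$, use (6.1). ∎

### 6.2 Local expansion

Let $r$ be fine, $z\in\mathcal G$ and $X_t=P_tz+\Psi_{0,t}$. Let $r_1$ be a dyadic scale comparable to $r^{7/6}$. Define $Y=B(X_\ell)$ for the near piece, and
$$
Y=B(X_\ell)+B'(X_\ell)\int_0^\ell P_{\ell-q}B_{\ge r_1}(X_q)\,dq\tag{6.4}
$$
for the far piece.

**Lemma 6.2.** *The following bounds hold uniformly in $x_0$.*

*(a) $|\mathbb EP_\tau Y(x_0)|\lesssim r^\theta\omega(\tau)$.*

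*(b) $\|P_\tau Y(x_0)\|_{L_p}$ is $\lessapprox r^{-8\beta}\omega(\tau)$ for the near piece, and $\lessapprox r^{-1}\tau^{-1/4}$ for the far piece.*

*(c) For the far piece and $v\in\mathscr X$, $\|P_\tau[B'(X_\ell)v](x_0)\|_{L_p}\lessapprox r^{-3/2}\omega(\tau)\|v\|$.*

*Proof.* Write $Z=(X_\ell)_{xy}$. For the far piece, $\sup_{q\le\ell}\|X_q-z\|\lesssim m^{1-\kappa}$ w.o.p. in $r$. Together with Lemma 6.1 and (6.1), this proves (b).

*Part (a), near piece.* Let $d=|x-y|$. By Lemma 4.1(a) and (4.2), the variance of $Z$ is $\gtrsim d$ and $|\mathbb EZ|\lesssim d\,\ell^{-(1+\kappa)/4}$. Since $\nabla V_r$ is odd,
$$
|\mathbb E\nabla V_r(Z)|\lesssim|\mathbb EZ|\,r^{-5}e^{-cd/r^2}.
$$
Integrating against (6.3) gives the bound $r^{1-8\beta}\ell^{-(1+\kappa)/4}\omega(\tau)\le r^{1/25}\omega(\tau)$.

*Part (a), far piece.* Now the variance of $Z$ is $\gtrsim m^2$, so $\mathbb EB(X_\ell)$ is negligible. Put $U=V*\vartheta_{r_1}$ and $Z'=(X_q)_{x'y'}$, and note that $\|U\|_{L_1}\lesssim1$. By symmetry in $x$ and $y$, the second term of (6.4) contributes at most a constant times
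$$
\int_{|x-y|>m^2}|\psi_{xy}|\,p_{\ell-q}(x,x')\,\big|\mathbb E[\nabla^2V_r(Z)\nabla U(Z')]\big|\;dq\,dx'\,dy'\,dx\,dy.\tag{6.5}
$$
Let $\alpha=r^{1-\kappa}$. Three regions make negligible contributions.

1. If $|z_{xy}|\ge m^{1-2\kappa}$, then $|Z|\ge m$ w.o.p., so $\nabla^2V_r(Z)$ is negligible.
2. If $\ell-q<\alpha^4$ and $|x-x'|>r^{-\kappa}\alpha^2$, then the heat kernel is negligible.
3. Outside region 2, suppose that $\ell-q\ge\alpha^4$ or $|y-y'|\ge\alpha^2$. Condition on $X_\ell(x)$, $X_q(x')$ and $X_q(y')$. By Lemma 4.1(a), $Z$ retains a variance $\gtrsim\alpha^2$, so the conditional mean of $\nabla^2V_r(Z)$ is negligible.

In the remaining region, write $Z'=kZ+\zeta+W$. Here $k\in\mathbb R$ and $\zeta\in\mathbb R^3$ are deterministic, and $W$ is a centred Gaussian vector independent of $Z$. Lemma 4.1(b) and (4.2) give
$$
|k-1|\lesssim r^{2-C\kappa}m^{-2},\qquad|\mathbb EZ'-\mathbb EZ|\lesssim r^{2-C\kappa}m^{-1},\qquad|\mathbb EZ|\lesssim m^{1-2\kappa}.
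$$
Hence $|\zeta|\lesssim r^{2-C\kappa}m^{-1}$.

Let $g$ be the density of $Z$, so that $g\lesssim m^{-3}$ and $|\nabla g|\lesssim m^{-4}$. Let $\bar U=\mathbb EU(\cdot+W)$. This function is even and bounded in $L_1$. Integration by parts gives
$$
\mathbb E[\nabla^2V_r(Z)\nabla U(Z')]=-k^{-1}\int G(w)\,\bar U(kw+\zeta)\,dw,\qquad G=g\nabla\Delta V_r+\nabla^2V_r\nabla g .
$$
The function $G_0(w)=g(0)\nabla\Delta V_r(w+\zeta/k)$ is odd about $-\zeta/k$, while $\bar U(kw+\zeta)$ is even about that point. We may therefore replace $G$ by $G-G_0$, and
$$
\|G-G_0\|_\infty\lesssim m^{-4}r^{-5}+m^{-3}|\zeta|\,r^{-7}\lesssim r^{-5-C\kappa}m^{-4}.
$$
In (6.5), the integral over $(q,x',y')$ contributes $\alpha^6$. By Lemma 4.3, the integral over $(x,y)$ contributes $m^{3-C\kappa}\tau^{-1/4}$. The product is $\lesssim r^{a-C\kappa}\tau^{-1/4}\le r^\theta\omega(\tau)$.

*Part (c).* Let $\|v\|\le1$ and $F(z')=P_\tau[B'(z')v](x_0)$. As above, $\mathbb EF(X_\ell)$ is negligible. The $L_2$ gradient of $F$ satisfies
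$$
|\nabla F(z')(x)|\lesssim\int|\psi_{xy}|\,|\nabla^3V_r(z'_{xy})|\,dy .
$$
Apply the Cauchy–Schwarz inequality, both parts of Lemma 4.3 and $\|\psi\|\lesssim\tau^{-1/2}$. W.o.p. this gives
$$
\|\nabla F(X_\ell)\|_{L_2}^2\lessapprox r^{-12}\cdot r^2\cdot r^3\tau^{-3/4}.
$$
The same quantity is always $\lesssim r^{-12}\tau^{-1/2}$. The Malliavin derivative of $F(X_\ell)$ has norm at most $\ell^{1/2}\|\nabla F(X_\ell)\|_{L_2}$. The Gaussian Poincaré inequality in $L_p$ now gives the bound $\lessapprox r^{-3/2}\tau^{-3/8}$. ∎

We say that a solution is *tame* on an interval if, for all $s\le t$ in it and all dyadic $r$,
$$
\|D_{s,t}\|\le|t-s|^{7/16},\qquad\|D_{s,t}-D^r_{s,t}\|\le|t-s|^{1/2+\beta}+r^{7/4}.\tag{6.6}
$$

**Lemma 6.3.** *If a solution started from $z$ is tame on $[0,\ell]$ and stays in $\mathcal G$ there, then $\|P_\tau(B(u_\ell)-Y)\|\lesssim r^\theta\omega(\tau)$.*

*Proof.* We use Lemma 6.1 on the segments joining $u_q$ to $X_q$. For the near piece, the error is $\lessapprox r^{-1-8\beta}\ell^{7/16}\omega(\tau)$. For the far piece there are three errors, each carrying a factor $\tau^{-1/4}$.

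- The second-order Taylor remainder at $X_\ell$ is $\lessapprox r^{-3}\ell^{7/8}\lessapprox r^{1/2}$.
- Replacing $D_{0,\ell}$ by $D^{r_1}_{0,\ell}$ costs $\lessapprox r^{-2}(\ell^{1/2+\beta}+r_1^{7/4})\lessapprox r^{4\beta}$.
- Replacing $u_q$ by $X_q$ in $D^{r_1}_{0,\ell}$ costs $\lessapprox r^{-2}r_1^{-2}\ell^{3/4}\ell^{7/16}\lessapprox r^{5/12}$.

Since $a\ll\beta$, these bounds suffice. ∎

### 6.3 An a priori estimate

**Proposition 6.4.** *Let $u$ be a solution of any model, with $u_0\in\mathcal G(\kappa,r_0)$. W.o.p. in $r_0$, the solution is tame on $[0,r_0^{200}]$ and stays in $\mathcal G(30\kappa,r_0^2)$ there. Moreover, for all $s\le t$ in this interval and all dyadic $r$,*
$$
\|D_{s,t}\|\le|t-s|^{9/20},\qquad\|D_{s,t}-D^r_{s,t}\|\lesssim r^\theta|t-s|^{1/2+2\beta}+(r\wedge r_0)^{1.85}.\tag{6.7}
$$

*Proof.* Consider the supremum, up to time $t$, of the ratios of the two sides in each inequality of (6.6). By (3.2) and Definition 3.1, it is continuous in $t$ and vanishes at zero. Let $\sigma$ be the first time it reaches one, capped at $r_0^{200}$. By Lemma 5.2, w.o.p. $u$ stays in $\mathcal G:=\mathcal G(30\kappa,r_0^2)$ until $\sigma$.

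Let $B$ be a piece at a scale $r\le r_0^{10}$. For $q\ge\ell$, let $Y_q$ be the variable $Y$ built from $u_{q-\ell}$ and the subsequent noise. Set $Y_q=0$ if $u_{q-\ell}\notin\mathcal G$. By Lemmas 6.2(a) and 6.3, for $\ell\le q\le\sigma$,
$$
B(u_q)=(Y_q-\mathbb E^{q-\ell}Y_q)+R_q,\qquad\|P_\tau R_q\|\lesssim r^\theta\omega(\tau).
$$
We integrate against $P_{t-q}$ over $[s,t]$. The remainder contributes $O(r^\theta|t-s|^{1/2+2\beta})$. By Lemma 6.1, the times $q<\ell$ contribute $O(r^{1.85})$.

By Lemmas 4.2 and 6.2(b), the centred term contributes, in every $L_p$, at most $\lessapprox r^{1.9-8\beta}$ for the near piece and $\lessapprox r|t-s|^{1/4}$ for the far piece. Since $Y$ is bounded by a power of $1/r$, a union bound over a grid in $(s,t,x)$ makes these estimates uniform, w.o.p. in $r$. Distinguishing whether $|t-s|^{1/4}\le r^{0.86}$, we have
$$
r^{0.999}|t-s|^{1/4}\le r^{1.85}+r^\theta|t-s|^{1/2+2\beta}.
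$$
Thus, w.o.p. in $r_0$, for all $r\le r_0^{10}$ and $s\le t\le\sigma$,
$$
\Big\|\int_s^tP_{t-q}B_r(u_q)\,dq\Big\|\lesssim r^\theta|t-s|^{1/2+2\beta}+r^{1.85}.
$$
For $r>r_0^{10}$, (6.1) bounds the same integral by $Cr^{-4}|t-s|\lesssim r|t-s|^{0.7}$. Summing over scales proves the second bound of (6.7) until $\sigma$.

Now take $r$ comparable to $|t-s|^{1/4}$. Lemma 6.1 gives $\|D^r_{s,t}\|\lessapprox r^2$, and the first bound of (6.7) follows. For small $r_0$, these bounds improve both inequalities in (6.6) by a factor of two. Hence $\sigma=r_0^{200}$. ∎

## 7 The regularised flows

Let $\Phi^\varepsilon_{s,t}$ be the solution map of the model $(\vartheta_\varepsilon,0)$. Let $\mathcal J^\varepsilon_{s,t}(z)$ be its derivative at $z$. We omit the index $s$ when it is zero. The pieces of this model vanish for $r\le\varepsilon/4$ and coincide with those of the Dirac model for $r\ge2\varepsilon$.

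Fix $\gamma>0$, let $T\le\varepsilon^\gamma$, and write $\mathcal G_\kappa=\mathcal G(\kappa,\varepsilon^\kappa)$. In this section, w.o.p. refers to $\varepsilon$. A random point is *good* if it lies in $\mathcal G_\kappa$ w.o.p. A process is *controlled* if, w.o.p., it stays in $\mathcal G_{30\kappa}$ and satisfies $\|D_{s,t}\|\le|t-s|^{9/20}$ on $[0,T]$.

Solutions from good points are controlled, by Proposition 6.4. By Lemma 5.2, so are convex combinations of solutions with a common good initial point. Each restart replaces $\kappa$ by $30\kappa$. The depth of nested restarts is bounded in terms of $\beta$ and $\gamma$, and all results below hold for sufficiently small $\kappa$.

For deterministic $B$, we write $A\prec B$ if $|A|\le\varepsilon^{-\zeta}B$ w.o.p. for every $\zeta>0$. When $|A|\le\varepsilon^{-C}B$ surely, this is equivalent to $\|A\|_{L_p}\lesssim\varepsilon^{-\zeta}B$ for all $p$ and $\zeta$. It is then preserved by integration and by conditional expectation. Suprema over time are obtained from union bounds over polynomial grids, using the bound on $D$ or (6.1) between grid points.

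By Lemmas 6.2(a) and 6.3, a flow $u$ started from a good point satisfies, for each fine piece and $q\ge\ell$,
$$
|\mathbb E^{q-\ell}P_\tau B(u_q)(x)|\prec r^\theta\omega(\tau).\tag{7.1}
$$

### 7.1 Sewing and integration by parts

**Lemma 7.1** (Sewing). *Let $t\le T$ and $d\in[\varepsilon,\varepsilon^{-1}]$, and let $B$ be a piece at a scale $r\ge\varepsilon^3$. Let $y$ be adapted. Let $Z_q=B'(u_q)y_q$ with $u$ controlled, or an average of such expressions over controlled processes. Assume that $\|Z_q\|\le\varepsilon^{-C}$ and $\|y_q\|\prec d$. If $r$ is fine, assume also that, for $s+2\ell\le q\le t$,*
$$
\|y_q-P_\ell y_{q-\ell}\|\prec d\ell^\beta,\qquad|\mathbb E^sP_\tau Z_q(x)|\prec r^\theta d\,\omega(\tau)(q-s)^{-1/2}.\tag{7.2}
$$
*Then*
$$
\Big\|\int_0^tP_{t-q}Z_q\,dq\Big\|\prec r^\theta t^{2\beta}d .
$$

*Proof.* If $r$ is not fine, then $r\ge\varepsilon^{C\kappa}$ and (6.1) suffices. Let $r$ be fine. By Lemma 6.1, the times $q<2\ell$ satisfy the required bound. For $q\ge2\ell$ we claim that
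$$
|P_\tau Z_q(x)|\prec r^\theta d\,\omega(\tau)\ell^{-1/2}.\tag{7.3}
$$
For the near piece, this follows from Lemma 6.1. For the far piece, replace $B'(u_q)y_q$ by $B'(X^{q-\ell}_q)P_\ell y_{q-\ell}$. The error is $\prec r^{-Ca}(r^{-3}\ell^{9/20}+r^{-2}\ell^\beta)d\tau^{-1/4}$. The new term is bounded by Lemma 6.2(c). Since $\ell^{1/2}=r^{2-2a}$ and $a\ll\beta$, (7.3) follows.

Set $\ell_0=0$ and $\ell_j=2^j\ell$ for $j\ge1$. Decompose
$$
Z_q=\mathbb E^0Z_q+\sum_{j\ge0}(\mathbb E^{q-\ell_j}-\mathbb E^{q-\ell_{j+1}})Z_q .
$$
There are $O(|\log\varepsilon|)$ nonzero terms. After applying $P_{t-q}$, the $j$-th term is $\prec r^\theta d\,\omega(t-q)\ell_{j+1}^{-1/2}$, by (7.2) and (7.3). Lemma 4.2 bounds its integral by $r^\theta d\,t^{2\beta}$. The first term obeys the same bound, because $\int_0^t\omega(t-q)q^{-1/2}dq\lesssim t^{2\beta}$.

Finally, the integral is Lipschitz in $x$ with constant $\varepsilon^{-C}t^{1/2}$, so a union bound gives the supremum norm. ∎

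For an adapted process $y$ and $s<q$, let
$$
\mathcal I(y)=\frac2{q-s}\int_s^{(s+q)/2}\langle y_{q'},\xi(dq')\rangle .
$$

**Lemma 7.2** (Bismut's formula). *Let $u_t=\Phi^\varepsilon_tz$ and $v_t=\mathcal J^\varepsilon_t(z)v_0$, where $z$ is good and $\|v_0\|\le1$. Suppose that $\sup_{t\le T}\|v_t\|<\varepsilon^{-1}$ w.o.p., and set $v$ to zero from the first time $\sigma$ at which its norm reaches $\varepsilon^{-1}$. For each fine piece and $s+2\ell\le q\le T$,*
$$
\big|\mathbb E^sP_\tau[B'(u_q)v_q-B(u_q)\mathcal I(v)](x)\big|\prec\varepsilon^{100}.\tag{7.4}
$$
*Moreover, if $y$ is adapted, polynomially bounded and $\|y_t\|\prec d$, where $d\ge\varepsilon$, then*
$$
\big|\mathbb E^s[P_\tau B(u_q)(x)\,\mathcal I(y)]\big|\prec r^\theta d\,\omega(\tau)(q-s)^{-1/2}.\tag{7.5}
$$

*Proof.* Let $\phi$ increase linearly from $0$ at time $s$ to $1$ at time $(s+q)/2$, and be constant elsewhere. Let $e=\varepsilon^N$ with $N$ large. On $[s,\sigma]$, the process $\hat u=u+e\phi v$ solves the equation with noise $\xi+ef$, where $f=\phi'v+O(e\varepsilon^{-C})$. Continue $\hat u$ after $\sigma$ with $f=0$, and let $\mathcal E$ be the stochastic exponential of $-e\int_s\langle f,\xi\rangle$.

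By Girsanov's theorem, $\mathbb E^s[B(\hat u_q)\mathcal E]=\mathbb E^sB(u_q)$. Expanding to first order in $e$ gives (7.4), with error $\varepsilon^{-C}(e+e^{-1}\mathbb P(\sigma\le T|\mathscr F_s)^{1/2})$.

For (7.5), note that $\mathcal I(y)$ is $\mathscr F_{q-\ell}$-measurable and $|\mathcal I(y)|\prec d(q-s)^{-1/2}$. Now apply (7.1). ∎

### 7.2 Stability

Initial vectors $v_0$ below may be random and $\mathscr F_0$-measurable.

**Proposition 7.3.** *Let $z$ be good, $\|v_0\|\le1$ and $v_t=\mathcal J_t^\varepsilon(z)v_0$. Then $\sup_{t\le T}\|v_t\|\le2$ w.o.p. For each $t\le T$ and dyadic $r$,*
$$
\|v_t-P_tv_0\|\le t^\beta\ \text{ w.o.p.},\qquad\Big\|\int_0^tP_{t-q}B_r'(\Phi^\varepsilon_qz)v_q\,dq\Big\|\prec r^\theta t^{2\beta}.\tag{7.6}
$$

*Proof.* By (6.1), the first bound of (7.6) holds for $t\le\varepsilon^{10}$. Suppose that it holds for $t\le S$, for all good initial points, and let $S'=S^{1-\beta/2}\wedge\varepsilon^\gamma$.

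Restart the flow on successive intervals of length $S$. Since $(1+S^\beta)^{S'/S+1}\to1$, we get w.o.p.
$$
\sup_{t\le S'}\|v_t\|\le2,\qquad\|v_q-P_{q-s}v_s\|\le4S^{-\beta/2}(q-s)^\beta\quad(s\le q\le S').
$$
Lemma 7.2 supplies the second condition of (7.2). Apply Lemma 7.1 with $d=S^{-\beta/2}$ and sum over the pieces. For $t\le S'$ this gives
$$
\|v_t-P_tv_0\|\prec S^{-\beta/2}t^{2\beta}\le S^{\beta/3}t^\beta .
$$
The first bound thus extends to $S'$. A bounded number of steps reaches $\varepsilon^\gamma$. A final application of Lemma 7.1, with $d=1$, gives the second bound. ∎

Let $n=\lceil\varepsilon^{-40}\rceil$. Call a pair $(z,z')$ *good* if $\|z'-z\|\le1$ w.o.p. and all the points $z_j=z+\frac jn(z'-z)$, $0\le j\le n$, are good. For a fine piece $B$, define
$$
H_t(z)=\mathbb E\,P_\tau B(\Phi^\varepsilon_tz)(x),
$$
where the expectation is over the noise only.

**Corollary 7.4.** *For a good pair, w.o.p. for all $j<n$,*
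$$
\sup_{t\le T}\big\|\Phi^\varepsilon_tz_{j+1}-\Phi^\varepsilon_tz_j-n^{-1}\mathcal J^\varepsilon_t(z_j)(z'-z)\big\|\le\varepsilon^{15}/n.\tag{7.7}
$$
*If $\|z'-z\|\prec d$ and $2\ell\le t\le T$, then*
$$
|H_t(z')-H_t(z)|\prec r^\theta\omega(\tau)t^{-1/2}d+\varepsilon^{10}.\tag{7.8}
$$

*Proof.* We first bound $\Lambda$, the supremum of the operator norms of the linearised propagators along $\Phi^\varepsilon z_j$ within $[0,T]$. Over times at most $2\varepsilon^{10}$, their norm is at most $2$. After a time between $\varepsilon^{10}$ and $2\varepsilon^{10}$, the image of a unit vector has Lipschitz constant $O(\varepsilon^{-5})$. It is then within $O(\varepsilon)$ of a combination of $O(\varepsilon^{-6})$ hat functions with bounded coefficients.

Apply Proposition 7.3 to these hat functions, at all multiples of $\varepsilon^{10}$. W.o.p. we obtain $\Lambda\lesssim\varepsilon^{-6}+\varepsilon\Lambda$, and hence $\Lambda\lesssim\varepsilon^{-6}$.

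The second derivative of the drift is $O(\varepsilon^{-6})$. Duhamel's formula and a continuity argument bound the left side of (7.7) by $C\varepsilon^{-24}n^{-2}$. To prove (7.8), expand $B$ along each step and use Lemma 7.2 with $s=0$. ∎

**Proposition 7.5** (Comparison of linearisations). *Let $\tilde\varepsilon\in\{\varepsilon,\varepsilon^2\}$ and let $z,\tilde z$ be good. Suppose that $\sup_{t\le T}\|\Phi^\varepsilon_tz-\Phi^{\tilde\varepsilon}_t\tilde z\|\le\varepsilon^{\theta/8}$ w.o.p. Then, for $\|v_0\|\le1$, w.o.p.*
$$
\sup_{t\le T}\|\mathcal J^\varepsilon_t(z)v_0-\mathcal J^{\tilde\varepsilon}_t(\tilde z)v_0\|\le\varepsilon^{\theta^2/100}.
$$

*Proof.* Denote the flows by $u,\tilde u$ and the linearised solutions by $v,\tilde v$. Put $y=v-\tilde v$ and $r_*=\varepsilon^{\theta/80}$. Suppose that, for some $d\ge r_*^\theta$,
$$
\|y_t-P_{t-s}y_s\|\prec d|t-s|^\beta\qquad(s\le t\le T).
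$$
By Proposition 7.3, this is true with $d=1$.

By (7.6), the scales $r<r_*$ contribute $\prec r_*^\theta|t-s|^{2\beta}$ to this increment. For $r\ge r_*$, the two models have the same pieces, and $r^{-6}\varepsilon^{\theta/8}\le r_*^4$. We may therefore replace $B'(u_q)v_q-B'(\tilde u_q)\tilde v_q$ by $B'(u_q)y_q$, with error $\prec r_*^4$.

Subtracting the identities (7.4) for the two flows gives
$$
\big|\mathbb E^sP_\tau[B'(u_q)y_q-B(u_q)\mathcal I(y)](x)\big|\prec r_*^4(q-s)^{-1/2}.
$$
Together with (7.5), this verifies (7.2). Lemma 7.1, applied on $[s,t]$, now improves $d$ to $T^\beta d+r_*^\theta$. After a bounded number of repetitions we reach $d=r_*^\theta=\varepsilon^{\theta^2/80}$. Since $y_0=0$, the claim follows. ∎

### 7.3 Approximation by the flow

**Proposition 7.6.** *Let $u$ solve a model of size at most $\varepsilon^{10}$, with a good initial point. Then, w.o.p.,*
$$
\sup_{t\le T}\|u_t-\Phi^\varepsilon_tu_0\|\le\varepsilon^{\theta/3}.
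$$

*Proof.* Write $\Phi=\Phi^\varepsilon$. For $A\in[\varepsilon^{\theta/2},1]$, consider the statement
$$
\|u_t-\Phi_{s,t}u_s\|\prec A|t-s|^{1/2+\beta}\qquad(s+\varepsilon^2\le t\le T).\tag{7.9}
$$

*Step 1: a first bound.* Put $h=(t-s)^{1/4}\ge\varepsilon^{1/2}$ and take a dyadic $r$ comparable to $h^{7/6}$. By (6.7), the scales below $r$ contribute $O(h^{2+8\beta})$ to each of the two solutions. The solutions differ by at most $2h^{9/5}$ on $[s,t]$. By Lemma 6.1 and (6.1), the difference of the remaining drift terms is $\lessapprox r^{-2}h^3h^{9/5}+h^4$.

The left side of (7.9) is thus $\prec|t-s|^{1/2+2\beta}$. In particular, (7.9) holds with $A=1$. For $t-s\le\varepsilon^{2/5}$, it already holds with $A=\varepsilon^{\theta/2}$.

*Step 2: conditional expectations.* Assume (7.9). We improve it on an interval of length $t\ge\varepsilon^{2/5}$, which we denote by $[0,t]$. Put
$$
\tilde u_q=\Phi_qu_0,\qquad y=u-\tilde u,\qquad d=At^{1/2}.
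$$
Then $\|y_q\|\prec d$; for $q<\varepsilon^2$ this follows from (6.7).

Let $B$ be a fine piece of the Dirac model at a scale $r\ge\varepsilon^{1/2}$, so that $\ell\ge\varepsilon^2$. The process $Z_q=B(u_q)-B(\tilde u_q)$ is an average of $B'(\cdot)y_q$ over convex combinations of $u$ and $\tilde u$. The first condition of (7.2) follows from (7.9), (7.7) and (7.6).

For the second condition, let $\tau_j=2^{-j}(q-s)$ and choose $J$ with $\tau_J\in[2\ell,4\ell)$. The Markov property of $\Phi$ gives
$$
\begin{aligned}
\mathbb E^sP_\tau Z_q(x)={}&H_{q-s}(u_s)-H_{q-s}(\tilde u_s)\\
&+\sum_{j=1}^J\mathbb E^s\big[H_{\tau_j}(u_{q-\tau_j})-H_{\tau_j}(\Phi_{q-2\tau_j,q-\tau_j}u_{q-2\tau_j})\big]\\
&+\mathbb E^sP_\tau\big[B(u_q)-B(\Phi_{q-\tau_J,q}u_{q-\tau_J})\big](x).
\end{aligned}
$$
All pairs appearing here are good, because each consists of two solutions with a common good starting point.

By (7.8), the first line is $\prec r^\theta d\,\omega(\tau)(q-s)^{-1/2}$. By (7.8) and (7.9), the sum is $\prec r^\theta A\,\omega(\tau)$. By Lemma 6.1, the last line is $\prec r^{-Ca}A\ell^{1/2+\beta}\omega(\tau)$ times $r^{-2}$ for the far piece, or times $r^{-1-8\beta}$ for the near piece. In either case it is $\prec r^\theta A\,\omega(\tau)$. Since $A\le d(q-s)^{-1/2}$, condition (7.2) holds.

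*Step 3: conclusion.* Apply Lemma 7.1 to the scales $r\ge\varepsilon^{1/2}$ and (6.7) to the smaller ones. By (6.1), the difference between the models contributes $O(\varepsilon^7)$. Therefore
$$
\|y_t\|\prec(A+\varepsilon^{\theta/2})\,t^{1/2+2\beta}+\varepsilon^{0.9}.
$$
Together with Step 1, this improves $A$ to $T^\beta A\vee\varepsilon^{\theta/2}$. After a bounded number of repetitions, (7.9) holds with $A=\varepsilon^{\theta/2}$. Times $t<\varepsilon^2$ are covered by (6.7). ∎

## 8 Comparison of two solutions

From now on $\gamma=\theta^2/400$.

**Proposition 8.1.** *Fix $r_0,T_*>0$ and a sufficiently small $\kappa$. Let $u,\tilde u$ solve two models of size at most $\varepsilon^{10}$, with the same noise. Let $\Omega_*$ be the event that*
$$
\|u_0-\tilde u_0\|\le\varepsilon,\qquad\tilde u_0\in\mathcal G(\kappa,r_0),\qquad u_t\in\mathcal G(\kappa,r_0)\ \text{ for all }t\le T_* .
$$
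*Then, for every $p$,*
$$
\mathbb P\Big(\Omega_*\cap\Big\{\sup_{t\le T_*}\|u_t-\tilde u_t\|>\varepsilon^{\gamma/6}\Big\}\Big)\le C_{p,r_0,T_*}|\log\varepsilon|^{-p}.
$$

*Proof.* Condition on the part of $\Omega_*$ that concerns the initial data. After increasing $\varepsilon$ to at most $\varepsilon^{1/2}$, we may assume that $T_0=\varepsilon^\gamma$ has the form $2^{-2^N}$. It then suffices to prove the bound with $\varepsilon^{\gamma/3}$. Put
$$
T_{k+1}=T_k^{1/2},\qquad\varepsilon_k=T_k^{1/\gamma},\qquad\Gamma_k=\varepsilon^2+T_k\mathbb Z_{\ge0}.
$$
These grids are nested. Let $K$ be the first index with $T_K\ge|\log\varepsilon|^{-1/2}$, so that $T_K\le|\log\varepsilon|^{-1/4}$. For small $\varepsilon$, we have $\mathcal G(\kappa,r_0)\subset\mathcal G(\kappa,\varepsilon_k^\kappa)$ for all $k\le K$.

Let $w=\tilde u-u$ and $\Delta=\varepsilon^{\theta/6}$. Let $\varsigma$ be the first time $s\in\Gamma_0$ at which $\|w_s\|>\Delta$, or $u_s\notin\mathcal G(\kappa,r_0)$, or $s>T_*$.

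*Step 1: the intermediate points are good.* W.o.p., for every $s\in\Gamma_0$ with $s<\varsigma$, all subdivision points $z_j$ of the pair $(u_s,\tilde u_s)$ lie in $\mathcal G_{30\kappa}$. We prove this by induction along the grid.

If it holds at $s$, then Proposition 6.4 bounds $D$ for both solutions on $[s,s+T_0]$. Their convex combinations start within distance $\Delta\le T_0^{1/4}$ of $u_s\in\mathcal G_\kappa$. Lemma 5.2 therefore places them in $\mathcal G_{30\kappa}$ at time $s+T_0$. The same argument on $[0,\varepsilon^2]$ starts the induction. It also gives $\|w_t\|\le3\varepsilon^{0.9}$ on that interval.

*Step 2: the finest grid.* Let $e_0=3\varepsilon^{\theta/3}$ and $e_{k+1}=e_k/T_k$. Thus $e_k\le e_0T_0^{-2}$ for all $k$. Denote by $(\mathrm H_k)$ the statement
$$
\|w_t-\mathcal J^{\varepsilon_k}_{s,t}(u_s)w_s\|\le T_k^2\|w_s\|+e_k
$$
for all $s\in\Gamma_k$ and $t\in\Gamma_0$ with $s<t\le(s+T_k)\wedge\varsigma$.

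By Proposition 7.6, $w_t$ differs from $\Phi^\varepsilon_{s,t}\tilde u_s-\Phi^\varepsilon_{s,t}u_s$ by at most $2\varepsilon^{\theta/3}$. By (7.7), this difference is the average of the vectors $\mathcal J^\varepsilon_{s,t}(z_j)w_s$, up to an error $\varepsilon^{15}$. The trajectories from the points $z_j$ stay within $3\Delta$ of the trajectory from $u_s$. Proposition 7.5 therefore allows us to replace each $z_j$ by $u_s$, with error $T_0^4\|w_s\|$. Hence $(\mathrm H_0)$ holds w.o.p. in $\varepsilon$.

*Step 3: passing to a coarser grid.* We show that $(\mathrm H_k)$ implies $(\mathrm H_{k+1})$, outside an event whose probability is negligible in $S:=T_{k+1}$.

Fix $s\in\Gamma_{k+1}$ and work on $\{s<\varsigma\}$. Put $t_i=s+iT_k$ for $0\le i\le1/S$. Let $L_{q,t}$ be the linearised propagator along $\Phi^{\varepsilon_{k+1}}_{s,\cdot}u_s$.

By Proposition 7.6, this trajectory and $\Phi^{\varepsilon_k}_{t_i,\cdot}u_{t_i}$ are both within $\varepsilon_{k+1}^{\theta/3}$ of $u$ on $[t_i,t_{i+1}]$. Proposition 7.5 and $(\mathrm H_k)$ then show that
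$$
f_{i,t}:=w_t-L_{t_i,t}w_{t_i}\qquad\text{satisfies}\qquad\|f_{i,t}\|\le2S^4\|w_{t_i}\|+e_k
$$
for $t\in\Gamma_0$ with $t_i<t\le t_{i+1}\wedge\varsigma$. For such $t$,
$$
w_t-L_{s,t}w_s=f_{i,t}+\sum_{j<i}L_{t_{j+1},t}\,f_{j,t_{j+1}} .
$$
The vector $f_{j,t_{j+1}}$ is $\mathscr F_{t_{j+1}}$-measurable. By Proposition 7.3, its propagation at most doubles its norm, and the same is true for $w_s$. Only polynomially many vectors in $1/S$ occur, so all these estimates hold together w.o.p. in $S$.

With $M=\max_{j\le i}\|w_{t_j}\|$, we obtain
$$
\|w_t-L_{s,t}w_s\|\le4S^3M+2e_k/S .
$$
The same inequality at the times $t_j$ gives $M\le3\|w_s\|+3e_k/S$. Since $S$ is small, $(\mathrm H_{k+1})$ follows.

*Step 4: conclusion.* Outside an event of probability negligible in $T_K$, both $(\mathrm H_K)$ and Proposition 7.3 apply on every interval of $\Gamma_K$. They give $\|w_t\|\le3\|w_s\|+e_K$. Hence, for $t\in\Gamma_0$ with $t\le\varsigma$,
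$$
\|w_t\|\le3^{T_*/T_K+3}(3\varepsilon^{0.9}+e_K)\le\varepsilon^{\theta/3-2\gamma-o(1)}<\Delta .
$$
On $\Omega_*$ this forces $\varsigma>T_*$. Between grid points, Step 1 gives $\|w_t\|\le\Delta+2T_0^{9/20}\le\varepsilon^{\gamma/3}$. ∎

## 9 Proof of the main result

Call a path *regular* if, for every $\kappa$ and $T$, it stays in $\mathcal G(\kappa,r_0)$ on $[0,T]$ for some $r_0>0$.

**Theorem 9.1** (Uniqueness and convergence). *Let $u\in\mathscr U^{1/500}$ be almost surely regular, with $u_0=z$. Then every solution in $\mathscr U$ with the same noise and initial condition equals $u$. Moreover, the convergence in Theorem 3.3(b) holds.*

*Proof.* Let $\tilde u\in\mathscr U^\delta$ be another solution, and choose $\beta<\delta\wedge10^{-3}$. Both solutions belong to a model of size zero. Apply Proposition 8.1, let $\varepsilon\to0$, and then let $r_0\to0$. This gives $\tilde u=u$.

For the convergence, take $\beta=10^{-3}$ and $\tilde u=u^{\varepsilon,\eta}$. Proposition 8.1, applied with the parameter $(\varepsilon\vee\eta)^{1/10}$, gives the claim with $c=\gamma/60$. ∎

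**Theorem 9.2** (Existence). *For $\nu_\lambda$-almost every $z$ there is a solution in $\mathscr U^{1/500}$ which starts from $z$, is almost surely regular, and is adapted to the filtration of $\xi$. Theorem 3.3(c) holds for these solutions.*

*Proof.* Take $\beta=10^{-3}$ and a Gaussian mollifier. By the facts recalled in Section 3.1, there are $(\varepsilon_n,\eta_n)\to0$ such that $\nu^{\varepsilon_n,\eta_n}\to\nu_\lambda$ weakly. Choose random variables $z_n$ and $z$ with these laws, independent of $\xi$, such that $z_n\to z$ almost surely. Let $u^n$ and $\tilde u^n$ solve the $n$-th model from $z_n$ and $z$, respectively.

The shape of $u^n$ is stationary. Divide $[0,T]$ into intervals of length $r_0^{200}$. At each left endpoint, apply Lemma A.2 and then Proposition 6.4. W.o.p. in $r_0$, uniformly in $n$, the process $u^n$ stays in $\mathcal G(30\kappa,r_0^2)$ on $[0,T]$ and satisfies (6.7) on each of these intervals. Since $\mathcal G(\kappa,r_0)$ is closed, $z$ also belongs to it w.o.p.

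Apply Proposition 8.1 to $u^n$ and $\tilde u^{n'}$. Let first $n,n'\to\infty$, then $\varepsilon\to0$, and finally $r_0\to0$. We find that
$$
\sup_{t\le T}\|u^n_t-\tilde u^{n'}_t\|\to0\qquad\text{in probability as }n,n'\to\infty .
$$
Both sequences therefore converge to the same continuous process $u$. Along a subsequence, they converge almost surely and locally uniformly.

For fixed $r$, the terms $D^r$ of $u^n$ converge uniformly to those of $u$, by (6.1). By Fatou's lemma, w.o.p. in $r_0$ the bounds above hold for infinitely many $n$ in the subsequence, and they then pass to $u$. Summing (6.7) over the finitely many intervals gives Definition 3.1 and (3.2) with $\delta=2\beta$. Letting $r_0\to0$, and $\kappa\to0$ along a sequence, shows that $u$ is almost surely regular.

By Fubini's theorem, these statements hold conditionally on $z$ for all $z$ in a Borel set of full $\nu_\lambda$-measure. For such $z$, the process $u$ is a limit of the strong solutions $\tilde u^n$, so it is adapted to the filtration of $\xi$. Stationarity and reversibility of the shape pass to the limit from $u^n$. ∎

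Let $\mathscr Z$ consist of the translates of the initial conditions in Theorem 9.2. The equations are translation invariant, so Theorems 9.1 and 9.2 prove Theorem 3.3.

## Appendix

Here $\rho$ is the standard Gaussian density, and all constants are uniform in $\varepsilon$ and $\eta$. Bounds on endpoint densities for other regularisations go back to [BFF, Bol]. We prove the version that we need.

**Lemma A.1.** *Under $\nu^{\varepsilon,\eta}$, the increments over $n$ disjoint intervals of lengths $s_1,\dots,s_n$ have a joint density bounded by $C_n\prod_if_i$. Here the $f_i$ are probability densities with $\|f_i\|_\infty\lesssim s_i^{-3/2}$ and $\int|x|^{2p}f_i\lesssim s_i^p$ for every integer $p$.*

*Proof.* Let $\pi_s$ be the polymer measure on $[0,s]$ and $g_s$ its endpoint density. Let $M(l)$ be the supremum, over $s\le s'\le l$, of $s^{3/2}$ times the maximal density of $z(s)$ under $\pi_{s'}$. By reversal symmetry, the same bound applies to increments ending at the right endpoint.

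*Decoupling.* Divide an interval into $n$ parts of lengths $s_i\le l$. Its polymer measure is $\bigotimes_i\pi_{s_i}$, weighted by $e^{-\lambda A}$ and normalised. Here $A\ge0$ is the interaction between different parts.

Consider two points in different parts, at distances $s$ and $t$ from the facing endpoints. Under the product measure, their difference has a density bounded by $M(l)(s\vee t)^{-3/2}$. Hence $\mathbb EA\le2n^2M(l)\sqrt l$. Jensen's inequality gives
$$
\pi_{s_1+\dots+s_n}\le\exp\big(2\lambda n^2M(l)\sqrt l\big)\bigotimes_i\pi_{s_i}.\tag{A.1}
$$

We will find $M_*$ and $l_0$ such that $M(l)\le M_*$ and $l\le l_0$ imply $M(2l)\le M_*$. The induction starts because, for fixed $\varepsilon$, the density of $\pi_s$ with respect to the Wiener measure tends uniformly to one as $s\to0$.

*Moments.* Assume that $M(l)\le M_*$. For $s\le l$, (A.1) gives $g_{2s}\le e^{\zeta_s}g_s*g_s$, with $\zeta_s=8\lambda M_*\sqrt s$. Take $l_0$ so small that $\sum_j\sqrt{\zeta_{2^{-j}l_0}}$ is small.

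Let $m_p(s)=s^{-p}\int x_1^{2p}g_s$. As $s\to0$, these numbers tend to the Gaussian moments. We have $m_1(2s)\le e^{\zeta_s}m_1(s)$, so $m_1\le2$. For $p\ge2$,
$$
m_p(2s)\le e^{\zeta_s}\big(2^{1-p}m_p(s)+\text{products of lower moments}\big).
$$
By induction on $p$, each $m_p$ is bounded by a constant which depends only on $p$.

The measure $g_s*g_s-e^{-\zeta_s}g_{2s}$ is nonnegative and has mass at most $\zeta_s$. The Cauchy–Schwarz inequality therefore gives $m_1(s)\le m_1(2s)+C\sqrt{\zeta_s}$. Summing over dyadic scales yields $m_1\ge1/2$.

*Densities.* The density $g_s$ is rotation invariant. The moment bounds give $|\hat g_s(k)|\le e^{-s|k|^2/8}$ for $s|k|^2\le c_0$, with an absolute $c_0>0$.

For $s|k|^2\ge c_0$, we have $|\hat g_s(k)|\le1-c(M_*)$. Indeed, the ball of radius $4\sqrt s$ carries mass at least $1/2$. For small $c$, the part of this ball where $|\cos(k\cdot x)|\ge1-c$ has volume at most $s^{3/2}/(4M_*)$, and hence mass at most $1/4$.

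Since $\int|\hat g_s|^2\lesssim M_*s^{-3/2}$, Fourier inversion gives, for $n\ge2$ and $s\le2l$,
$$
\|g_{s/n}^{*n}\|_\infty\le s^{-3/2}\big(C_1+n^{3/2}(1-c(M_*))^{n-2}M_*\big),
$$
with an absolute constant $C_1$. Set $M_*=2(C_1+1)$ and choose $n$ so that the bracket is at most $C_1+1$.

For $s\le s'\le2l$, divide $[0,s]$ into $n$ equal parts and $[s,s']$ into two. Decrease $l_0$ so that the exponential in (A.1) is at most $2$. Then $M(2l)\le M_*$, which closes the induction.

Finally, apply (A.1) to a partition of $[0,1]$ into boundedly many parts of length at most $l_0/2$ which contains the endpoints of the given intervals. ∎

**Lemma A.2.** *For every $\kappa>0$, the $\nu^{\varepsilon,\eta}$-measure of the complement of $\mathcal G(\kappa,r_0)$ is negligible in $r_0$.*

*Proof.* The bound on $O_r$ follows from Lemma A.1 and Kolmogorov's criterion.

For $\mathcal C_r$, it suffices to treat the part $I'$ of $I^c$ on one side of $I$. Let $A$ be the measure of $\{(x,y)\in I\times I':|z_{xy}|<r\}$. Expand $\mathbb EA^p$. Order the $p$ points in $I$, and the $p$ points in $I'$, by their distance from the common endpoint. Denote the successive gaps by $s_i$ and $t_i$.

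By Lemma A.1, the positions relative to that endpoint have a joint density bounded by $C_pF\otimes G$, where for every $q\ge1$
$$
\|F\|_{L_q}\lesssim\prod_is_i^{-\frac32(1-1/q)},\qquad\|G\|_{L_q}\lesssim\prod_it_i^{-\frac32(1-1/q)} .
$$
By Young's inequality, the probability of the $p$ contacts is $\lesssim r^{3p}\|F\|_{L_q}\|G\|_{L_{q'}}$, where $q'$ is the conjugate exponent. Choose $q$ with $\frac32(1-1/q)=\frac12+\frac\kappa{12}$. The probability is then
$$
\lesssim r^{3p}\prod_is_i^{-1/2-\kappa/12}\,t_i^{-1+\kappa/12}.
$$
Integrating over the gaps gives $\|A\|_{L_p}\lesssim r^3|I|^{1/2-\kappa/12}$. For $|I|\ge r^6$, this is at most $r^{3-\kappa/2}|I|^{1/2}$. A union bound over dyadic scales and grid intervals completes the proof. ∎
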